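\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Tt}{\mathbb T}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Cc}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\RR}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mes}{\operatorname{mes}}

\begin{document}

\title[Dual lattices and absolutely continuous spectrum]{A Brjuno condition through dual lattices and the Dinaburg--Sinai theorem in several frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\Zz$ with a small analytic quasi-periodic potential and a frequency $\alpha\in\Tt^d$. For $d=1$ they have absolutely continuous spectrum whatever the frequency. For $d\ge2$ we give explicit conditions for its presence and for its absence, in terms of a lattice attached to $\alpha$ and of the dual lattice. It is present when a Brjuno-type integral coupling the two lattices converges. This covers all Brjuno vectors, all frequencies when $d=1$, and some doubly exponentially Liouville vectors. For an explicit residual set of frequencies, the potential $2\lambda\sum_i\cos2\pi\theta_i$ has purely singular continuous spectrum for every $\lambda\ne0$. For $d=2$ the two results determine the critical exponent of uniform approximation: the bound $\min_{0<|k|\le K}\|k\cdot\alpha\|\le e^{-K^a}$ for all large $K$ excludes absolutely continuous spectrum for this potential when $a>1$, and does not when $a<1$.
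\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $v\colon\Tt^d=\Rr^d/\Zz^d\to\Rr$ be real analytic and consider on $\ell^2(\Zz)$ the operators
\[
(H_{\alpha,\theta}\psi)(n)=\psi(n+1)+\psi(n-1)+\lambda v(\theta+n\alpha)\psi(n).
\]
Throughout, $\alpha$ is \emph{rationally independent}: $k\cdot\alpha\notin\Zz$ for all $k\in\Zz^d\setminus\{0\}$. One of the oldest questions about these operators is whether some of the absolutely continuous spectrum of the Laplacian survives for small $\lambda\neq0$. Dinaburg and Sinai~\cite{DS} proved that it does for Diophantine frequencies, and R\"ussmann~\cite{Ru} reached the Brjuno condition (both papers treat the continuum analogue). For $d=1$, Avila, Fayad and Krikorian~\cite{AFK} removed the arithmetic condition altogether; see also~\cite{HY}.

Less is known for $d\ge2$. Bourgain~\cite{Bo} showed that for two frequencies the coupling threshold for \emph{purely} absolutely continuous spectrum must depend on $\alpha$. According to~\cite{HWZ,Cai}, Avila and Jitomirskaya have constructed super-Liouville vectors in $\Tt^2$ for which a typical analytic potential has no absolutely continuous spectrum. On the other side, Hou, Wang and Zhou~\cite{HWZ} found absolutely continuous spectrum for the so-called weak Liouvillean vectors, and for certain super-Liouville vectors in $\Tt^2$. The size of the small divisors is therefore not the deciding factor. These results leave open which feature of $\alpha$ separates the two behaviours, and whether the failure occurs for the standard potential
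\[
v_0(\theta)=2\cos2\pi\theta_1+\dots+2\cos2\pi\theta_d .
\]

Our first aim is a sufficient condition which contains both the Brjuno case and the case $d=1$. We start from an idea of Chevallier, Lopes Dias, Gaiv\~ao, Marnat and Moshchevitin~\cite{CLGMM}. They linearize flows on the torus by eliminating the Fourier modes outside a shrinking resonant set, and they read the size of this set from the orbit of a lattice under the diagonal flow. We follow the dual lattice as well. With $|\cdot|$ the $\ell^1$-norm and $\|\cdot\|$ the sup-distance to the nearest integer point, put for $t\ge0$
\[
\Delta(t)=\log\min_{k\in\Zz^d\setminus\{0\}}\max\{|k|,e^t\|k\cdot\alpha\|\},\qquad
\Delta^*(t)=\log\min_{q\ge1}\max\{q,e^t\|q\alpha\|\}.
\]
Up to a rescaling of time, $\Delta$ is the function of~\cite{CLGMM}. It records the best approximations to the linear form, while $\Delta^*$ records the best simultaneous approximations. Both are piecewise affine with slopes $0$ and $1$. Define
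\[
I_\alpha:=\int_0^\infty e^{-\Delta(t)}\,dt,\qquad
J_\alpha:=\int_0^\infty e^{-\Delta(t)}\,d\Delta^*(t).
\]
By \cite[Theorem 1.1]{CLGMM}, $I_\alpha<\infty$ is the Brjuno condition. Clearly $J_\alpha\le I_\alpha$. If $d=1$, then $\Delta^*=\Delta$ and $J_\alpha=1$ for every $\alpha$.

\begin{theorem}\label{thm:presence}
Let $d\ge1$, let $v$ be real analytic, and assume that $J_\alpha<\infty$. If $|\lambda|$ is small enough, then for a set of energies of positive measure the Schr\"odinger cocycle is analytically conjugate to a cocycle of rotations. In particular, $H_{\alpha,\theta}$ has absolutely continuous spectrum for every $\theta$.
\end{theorem}

Our second aim is to show that the same comparison between the two lattices detects the loss of absolutely continuous spectrum. The \emph{order} of a rational vector $\beta$ is the least $q\ge1$ with $q\beta\in\Zz^d$. A \emph{resonance} of $\beta$ is a nonzero $k\in\Zz^d$ with $k\cdot\beta\in\Zz$.

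\begin{defn}\label{def:unb}
The vector $\alpha$ is \emph{unbalanced} if there are $\varepsilon\in(0,1]$ and rational vectors $\beta_n$, of orders $q_n\to\infty$ and with resonances $k_n$, such that
\[
|k_n|=o(\log q_n)\qquad\text{and}\qquad\|\alpha-\beta_n\|\le\exp(-q_n^{1+\varepsilon}).
\]
\end{defn}

Such vectors form a residual set when $d\ge2$, and for them $e^{-\Delta}\Delta^*$ is unbounded (Remark~\ref{rem:unb}).

\begin{theorem}\label{thm:absence}
Let $d\ge2$ and let $\alpha$ be unbalanced. Assume one of the following:
\begin{enumerate}
\item $v=v_0$ and $\lambda\ne0$;
\item $v$ is real analytic, its maximum is attained at only one point and is nondegenerate, and $\lambda$ lies outside a set of Hausdorff dimension zero which depends on $v$ and $\alpha$.
\end{enumerate}
Then the Lyapunov exponent is positive at almost every energy, and $H_{\alpha,\theta}$ has purely singular continuous spectrum for every $\theta$.
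\end{theorem}

For two frequencies, these theorems determine the critical exponent in terms of the smallest divisor
\[
\Omega(K):=\min_{0<|k|\le K}\|k\cdot\alpha\|.
\]

\begin{theorem}\label{thm:sharp}
Let $d=2$.
\begin{enumerate}
\item If $\Omega(K)\le\exp(-K^{1+\varepsilon})$ for some $\varepsilon>0$ and all large $K$, then $\alpha$ is unbalanced. Hence $\lambda v_0$ has no absolutely continuous spectrum for any $\lambda\ne0$.
\item There is $\alpha$ with $\Omega(K)\le\exp(-K/\log K)$ for all large $K$ and $J_\alpha<\infty$. For it, every analytic potential has absolutely continuous spectrum at small coupling.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:absence} goes beyond the reported result of Avila and Jitomirskaya in two ways: the frequencies and the potentials are given by explicit conditions, and the standard potential is covered at every coupling. We have not seen their proof. Theorem~\ref{thm:presence} is stated for every $d$ and asks for no Diophantine direction. We do not claim that it contains the results of~\cite{HWZ}.

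The proof of Theorem~\ref{thm:presence} has the structure of the scheme in~\cite{CLGMM}: an elimination of far from resonant modes, followed by a gain in norm because the remaining modes are long. The elimination step goes back to Koch~\cite{Ko}, and for cocycles to the work of Hou and You~\cite{HY} among others. That a good rational approximation gives a gain large enough to offset unbounded Birkhoff sums is the mechanism of~\cite{AFK}. What is added here is the choice of the scales by $\Delta$ and of the widths by $\Delta^*$.

In Theorem~\ref{thm:absence} the short resonance moves the spectrum of the periodic approximant, as the phase varies, by much more than the length $1/q_n$ of a typical band. Most energies then visit a gap. Last~\cite{La} destroyed absolutely continuous spectrum by such a slow sweep, for potentials of bounded variation. Algebraic lower bounds for periodic gaps appear in~\cite{CEY}, and the passage from periodic approximants to the set of zero exponent is in the spirit of~\cite{AD}.

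Our two conditions are not complementary, so we do not obtain a characterization of all frequencies. In particular, the exponent $a=1$ is left undecided.

Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:dioph} contains the arithmetic, including the arithmetic statements of Theorem~\ref{thm:sharp}. Theorems~\ref{thm:presence} and~\ref{thm:absence} are proved in Sections~\ref{sec:red} and~\ref{sec:abs}. The appendices contain the elimination step and two lower bounds.

\section{Preliminaries}\label{sec:prelim}

We have $\|k\cdot x\|\le|k|\,\|x\|$, and $|1-e^{2\pi ix}|\ge4\|x\|$ for $x\in\Rr$. For $r>0$, let $\A_r$ be the Banach algebra of functions $f\colon\Tt^d\to\Cc$ with
\[
|f|_r:=\sum_{k\in\Zz^d}|\hat f(k)|e^{r|k|}<\infty .
\]
Every real analytic function lies in some $\A_r$. The maps $f\mapsto\bar f$ and $f\mapsto f^+:=f(\cdot+\alpha)$ are isometries. If $\hat f(k)=0$ for $|k|\le\ell$, then
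\begin{equation}\label{eq:improve}
|f|_{r-s}\le e^{-s\ell}|f|_r,\qquad 0<s<r.
\end{equation}

The \emph{Schr\"odinger cocycle} is generated over $\theta\mapsto\theta+\alpha$ by
\[
S_E(\theta)=\begin{pmatrix}E-\lambda v(\theta)&-1\\1&0\end{pmatrix}.
\]
For any frequency, rational or not, let $L(\alpha,E)\ge0$ and $N(\alpha,E)$ be the Lyapunov exponent and the integrated density of states, both averaged over $\theta$. All spectra lie in $[-E_*,E_*]$, where $E_*=2+|\lambda|\sup|v|$, and $L>0$ outside this interval. We use the following facts; see the survey~\cite{Da}.
\begin{itemize}
\item (Thouless) $L(\alpha,z)=\int\log|z-E|\,dN(\alpha,E)$ for $z\in\Cc$.
\item (Ishii, Pastur, Kotani; Last and Simon~\cite{LS}) For rationally independent $\alpha$ and every $\theta$, the absolutely continuous spectrum of $H_{\alpha,\theta}$ is the essential closure of $\{E\in\Rr:L(\alpha,E)=0\}$.
\item (Gordon) If $\liminf_{q\to\infty}q^{-1}\log\|q\alpha\|=-\infty$, then no $H_{\alpha,\theta}$ has an eigenvalue.
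\end{itemize}

\section{Diophantine approximations}\label{sec:dioph}

\subsection{The two lattices}
The lattices
\[
\{(k,k\cdot\alpha+l):k\in\Zz^d,\ l\in\Zz\}\quad\text{and}\quad\{(a-q\alpha,q):a\in\Zz^d,\ q\in\Zz\}
\]
are dual. After normalization, $\Delta$ and $\Delta^*$ are the logarithms of their shortest vectors along the diagonal flow and its dual. Both functions are continuous and nondecreasing, and they vanish at $0$. For an integer $K\ge1$ put
\[
T(K):=\frac K{\Omega(K)},\qquad Q(K):=\min_{q\ge1}\max\{q,T(K)\|q\alpha\|\}.
\]

\begin{lemma}\label{lem:J}
$J_\alpha\le\sum_{j\ge0}2^{-j}\log Q(2^j)\le2J_\alpha$.
\end{lemma}
\begin{proof}
We have $\Delta(t)\le\log K$ if and only if $e^t\le T(K)$. Hence
\[
\log Q(K)=\Delta^*(\log T(K))=\int_{\{\Delta\le\log K\}}d\Delta^*.
\]
It remains to note that the sum of $2^{-j}$ over $2^j\ge e^{\Delta(t)}$ lies between $e^{-\Delta(t)}$ and $2e^{-\Delta(t)}$.
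\end{proof}

\subsection{Resonant rotation numbers}
Put $K_j=2^j$, $T_j=T(K_j)$, $Q_j=Q(K_j)$, and
\begin{equation}\label{eq:data}
\sigma_j:=(K_jQ_j)^{-d-1},\qquad\ell_j:=\max\{K_j,\ \sigma_jT_j/Q_j\}.
\end{equation}
Let $\RR_j$ be the set of $\rho\in\Tt$ such that $\|k\cdot\alpha-\rho\|\le\sigma_j$ for some $|k|\le\ell_j$. The length $\ell_j$ may be far larger than any power of $1/\sigma_j$. Still, $\RR_j$ is small, because the points $k\cdot\alpha$ then form few clusters.

\begin{lemma}\label{lem:R}
$\mes\RR_j\le2\cdot3^d\,2^{-j}$.
\end{lemma}
\begin{proof}
If $\ell_j=K_j$, then $\RR_j$ is a union of at most $(3K_j)^d$ intervals of length $2\sigma_j$. Otherwise, choose $q\le Q_j$ with $\|q\alpha\|\le Q_j/T_j$. For $|k|\le\ell_j$ we have $\|q\,k\cdot\alpha\|\le\sigma_j$. Thus $\|q\rho\|\le(q+1)\sigma_j$ on $\RR_j$, and $\mes\RR_j\le4Q_j\sigma_j\le4/K_j$.
\end{proof}

\subsection{Unbalanced vectors}

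\begin{remark}\label{rem:unb}
Let $d\ge2$. Every ball meets a hyperplane $k\cdot x\in\Zz$, and that hyperplane has rational points of arbitrarily large order in the ball. So for each $n$, the rationals having a resonance with $n|k|\le\log q$ are dense, and the unbalanced vectors are residual.

If $\alpha$ is unbalanced, take $e^t=1/\|\alpha-\beta_n\|$. Then $\Delta(t)\le\log|k_n|$. For large $n$ we have $\|q\alpha\|\ge1/(2q_n)$ whenever $1\le q<q_n$, so $\Delta^*(t)\ge\log q_n$. Therefore $J_\alpha\ge e^{-\Delta(t)}\Delta^*(t)\ge\log q_n/|k_n|\to\infty$.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} (1)]
We show that $\alpha$ is unbalanced; the last assertion is then Theorem~\ref{thm:absence}. The argument uses independent triples of best approximations, a classical device of Jarn\'ik.

Let $\omega=(\alpha,1)$ and let $p_n=(\hat p_n,p_{n,3})\in\Zz^3$ be the best approximation vectors to this linear form. Thus $|\hat p_n|$ increases strictly, $\xi_n:=|p_n\cdot\omega|$ decreases strictly, and $\Omega(K)=\xi_n$ for $|\hat p_n|\le K<|\hat p_{n+1}|$. After decreasing $\varepsilon$, we have for large $n$
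\begin{equation}\label{eq:xi}
\xi_n\le\exp(-|\hat p_{n+1}|^{1+\varepsilon}).
\end{equation}
The vectors $p_n$ and $p_{n+1}$ are not proportional. Write $p_n\times p_{n+1}$ as an integer multiple of a primitive vector $y_n=(a_n,q_n)$ with $q_n\ge0$. The first two coordinates of the identity
\[
(p_n\times p_{n+1})\times\omega=(p_n\cdot\omega)p_{n+1}-(p_{n+1}\cdot\omega)p_n
\]
give $|q_n\alpha-a_n|\le\eta_n:=2|\hat p_{n+1}|\xi_n$. Since $\eta_n\to0$, we get $q_n\to\infty$, so $y_n\ne y_{n-1}$ for infinitely many $n$.

Take a large such $n$. Then $p_{n-1}\cdot y_n\ne0$, since otherwise $y_n$ and $y_{n-1}$ would be orthogonal to the same plane. Hence
\[
1\le|p_{n-1}\cdot y_n|\le q_n\xi_{n-1}+|\hat p_{n-1}|\eta_n\le q_n\xi_{n-1}+\tfrac12 .
\]
By \eqref{eq:xi}, $q_n\ge\frac12\exp(|\hat p_n|^{1+\varepsilon})$. So $\beta_n=a_n/q_n$, which has order $q_n$, has the resonance $\hat p_n$ of length $o(\log q_n)$. Finally, $q_n\le|\hat p_n|\,|\hat p_{n+1}|$ gives $|\hat p_{n+1}|\ge q_n/\log q_n$. Then \eqref{eq:xi} yields $\|\alpha-\beta_n\|\le\eta_n\le\exp(-q_n^{1+\varepsilon/2})$.
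\end{proof}

\subsection{A family of examples}
We use vectors with alternating denominators, of the kind considered by Yoccoz~\cite{Yo}. Let $P_n$ be a power of $2$ for odd $n$ and a power of $3$ for even $n$, with $P_1\ge4$ and $P_{n+1}\ge P_n^4$. Put
\[
\alpha=\Big(\sum_{n\text{ odd}}\frac1{P_n},\ \sum_{n\text{ even}}\frac1{P_n}\Big).
\]

\begin{lemma}\label{lem:ex}
For $P_n\le K<P_{n+1}$ we have $P_n/P_{n+2}\le\Omega(K)\le2P_n/P_{n+2}$. In particular $\alpha$ is rationally independent. If $\sum_nP_n^{-1}\log P_{n+1}<\infty$, then $J_\alpha<\infty$.
\end{lemma}
\begin{proof}
Let $\beta$ be the truncation that keeps $P_1,\dots,P_{n+1}$. Its coordinates have the coprime denominators $P_n$ and $P_{n+1}$, and $\|\alpha-\beta\|\le2/P_{n+2}$. Let $0<|k|\le K$.

If $k$ is a resonance of $\beta$, it is $lP_n$ times the basis vector of the coordinate with denominator $P_n$. Then $\|k\cdot\alpha\|$ lies between $|l|P_n/P_{n+2}$ and twice this number, and $l=1$ is allowed. If $k$ is not a resonance, then
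\[
\|k\cdot\alpha\|\ge\frac1{P_nP_{n+1}}-\frac{2P_{n+1}}{P_{n+2}}\ge\frac1{P_{n+1}^2}\ge\frac{2P_n}{P_{n+2}} .
\]
This proves the bounds on $\Omega$. They give $T(K)\le P_{n+1}P_{n+2}$, and the choice $q=P_nP_{n+1}$ gives $Q(K)\le P_{n+1}^3$. So the indices with $P_n\le2^j<P_{n+1}$ contribute at most $6P_n^{-1}\log P_{n+1}$ to the series in Lemma~\ref{lem:J}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} (2)]
Take $P_1$ large, and let $P_{n+1}$ be the least power of the required prime that exceeds $\exp(2P_n/\log P_n)$. Then $P_n^{-1}\log P_{n+1}\le3/\log P_n$ is summable, so $J_\alpha<\infty$. For $P_n\le K<P_{n+1}$,
\[
\Omega(K)\le2P_n\exp(-2P_{n+1}/\log P_{n+1})\le\exp(-K/\log K).
\]
The last assertion is Theorem~\ref{thm:presence}.
\end{proof}

The choice $P_{n+1}\ge\exp(P_n^2)$ gives vectors that satisfy the hypothesis of Theorem~\ref{thm:sharp}~(1).

\section{Reducibility to rotations}\label{sec:red}

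\subsection{Cocycles of the disc}
We identify $\mathrm{PSL}(2,\Rr)$ with the automorphism group of the unit disc and write
\[
R_\varphi(z)=e^{i\varphi}z,\qquad U_g(z)=\frac{z+g}{1+\bar gz}.
\]
Then $U_g^{-1}=U_{-g}$ and
\begin{equation}\label{eq:comm}
R_\phi U_g=U_{e^{i\phi}g}R_\phi .
\end{equation}
We consider cocycles $A=R_\varphi U_g$, where $\varphi,g\in\A_r$, $\varphi$ is real and $|g|_r<1$. The conjugate of $A$ by $B$ is $(B^+)^{-1}AB$.

On the unit circle, $A$ lifts to $x\mapsto x+\varphi+2\arg(1+ge^{-ix})$. The mean displacement along an orbit does not depend on the orbit~\cite{He}. We denote it by $2\pi\rho$ and call $\rho$ the \emph{rotation number}. It is preserved by conjugations by $R_\phi$ and $U_h$. The formula for the lift shows that
\begin{equation}\label{eq:rot}
|\hat\varphi(0)-2\pi\rho|\le\pi|g|_r .
\end{equation}

\subsection{Removing the far from resonant modes}
The next statement is the analogue for cocycles of \cite[Theorem 4.1]{CLGMM}. Its proof is in Appendix~\ref{app:elim}.

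\begin{proposition}\label{prop:elim}
There is an absolute constant $\sigma_*>0$ with the following property. Let $0<\sigma\le\sigma_*$, $\rho\in\Rr$ and $|\varphi-2\pi\rho|_r+|g|_r\le\sigma^3$. Then there is $h\in\A_r$ with $|h|_r\le|g|_r/\sigma$ such that $U_h$ conjugates $R_\varphi U_g$ to $R_{\varphi'}U_{g'}$, where
\begin{enumerate}
\item $\hat g'(k)=0$ whenever $\|k\cdot\alpha-\rho\|>\sigma$;
\item $|g'|_r\le2|g|_r$ and $|\varphi'-2\pi\rho|_r\le2\sigma^3$.
\end{enumerate}
\end{proposition}

\subsection{The iteration}
We use the data \eqref{eq:data}, and we let the loss of analyticity at step $j$ be
\[
s_j:=6K_j^{-1}\log(1/\sigma_{j+1}).
\]
By Lemma~\ref{lem:J}, $\sum s_j<\infty$ when $J_\alpha<\infty$.

\begin{lemma}[One step]\label{lem:step}
Let $j$ be larger than an absolute constant and let $r>s_j$. Suppose that $R_\varphi U_g$ has rotation number $\rho\notin\RR_j$ and that $|\varphi-2\pi\rho|_r+|g|_r\le\sigma_j^3$. Then there are $h,\phi\in\A_r$, with $\phi$ real and $|h|_r\le|g|_r/\sigma_j$, such that $U_hR_\phi$ conjugates $R_\varphi U_g$ to $R_{\tilde\varphi}U_{\tilde g}$, where
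\[
|\tilde\varphi-2\pi\rho|_{r-s_j}+|\tilde g|_{r-s_j}\le\sigma_{j+1}^3,\qquad
e^{|\phi|_r}|\tilde g|_{r-s_j}\le2\sigma_{j+1}^3|g|_r .
\]
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:elim} with $\sigma=\sigma_j$. Since $\rho\notin\RR_j$, the function $g'$ has no modes with $|k|\le\ell_j$. By \eqref{eq:improve},
\[
|g'|_{r-s_j}\le2e^{-s_j\ell_j}|g|_r .
\]
Let $\phi$ be the real trigonometric polynomial of mean zero such that $\phi^+-\phi$ consists of the modes $0<|k|\le K_j$ of $\varphi'$. These modes satisfy $\|k\cdot\alpha\|\ge1/T_j$, and $T_j\le Q_j\ell_j/\sigma_j$ by \eqref{eq:data}. Hence
\[
|\phi|_r\le\tfrac12\sigma_j^3T_j\le\tfrac12\sigma_j^2Q_j\ell_j\le\frac{\ell_j}{2K_j}\le\frac{s_j\ell_j}4 .
\]
This bound may be huge, but it is dominated by the gain $s_j\ell_j$. By \eqref{eq:comm}, conjugation by $R_\phi$ gives $\tilde\varphi=\varphi'+\phi-\phi^+$ and $\tilde g=e^{-i\phi}g'$. Using $\ell_j\ge K_j$,
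\[
e^{|\phi|_r}|\tilde g|_{r-s_j}\le2e^{2|\phi|_r-s_j\ell_j}|g|_r\le2e^{-s_jK_j/2}|g|_r=2\sigma_{j+1}^3|g|_r .
\]
The nonconstant part of $\tilde\varphi$ has only modes $|k|>K_j$, so its norm in $\A_{r-s_j}$ is at most $2\sigma_j^3\sigma_{j+1}^6$. By \eqref{eq:rot}, the mean of $\tilde\varphi$ is within $\pi|\tilde g|_{r-s_j}$ of $2\pi\rho$. Altogether,
\[
|\tilde\varphi-2\pi\rho|_{r-s_j}+|\tilde g|_{r-s_j}\le(4+2\pi)\sigma_j^3\sigma_{j+1}^3\le\sigma_{j+1}^3 .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:cocycle}
Let $J_\alpha<\infty$ and $r>0$. Let $j_0$ be large enough for Lemma~\ref{lem:step} and such that $\sum_{j\ge j_0}s_j\le r/2$. Suppose that $A=R_\varphi U_g$ has rotation number $\rho\notin\bigcup_{j\ge j_0}\RR_j$ and that $|\varphi-2\pi\rho|_r+|g|_r\le\sigma_{j_0}^3$. Then $A$ is conjugate to a cocycle of rotations by a matrix with entries in $\A_{r/2}$.
\end{theorem}
\begin{proof}
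Put $r_{j_0}=r$ and $r_{j+1}=r_j-s_j$. Iterating Lemma~\ref{lem:step} produces $\varphi_j,g_j,h_j,\phi_j\in\A_{r_j}$, and by induction
\[
\exp\Big(\sum_{j_0\le i<j}|\phi_i|_{r_i}\Big)\,|g_j|_{r_j}\le\sigma_j^3 .
\]
By \eqref{eq:comm} we can move all rotations to the right:
\[
U_{h_{j_0}}R_{\phi_{j_0}}\cdots U_{h_j}R_{\phi_j}=B_jR_{\phi_{j_0}+\dots+\phi_j},\qquad
B_j=U_{\tilde h_{j_0}}\cdots U_{\tilde h_j},
\]
where $\tilde h_j=e^{i(\phi_{j_0}+\dots+\phi_{j-1})}h_j$. Thus $|\tilde h_j|_{r/2}\le\sigma_j^2$. Since $U_h$ has the matrix $(1-h\bar h)^{-1/2}\left(\begin{smallmatrix}1&h\\\bar h&1\end{smallmatrix}\right)$, the products $B_j$ converge in $\A_{r/2}$ to some $B$. At each $\theta\in\Tt^d$, the map $(B_j^+)^{-1}AB_j$ sends $0$ to a point of modulus $|g_{j+1}(\theta)|$, which tends to $0$. So $(B^+)^{-1}AB$ fixes $0$ and is a rotation.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:presence}}
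Let $v\in\A_r$. Take $j_0$ as in Theorem~\ref{thm:cocycle} and, by Lemma~\ref{lem:R}, so large that $\RR=\bigcup_{j\ge j_0}\RR_j$ has measure less than $1/10$.

Write $E\in[-1,1]$ as $2\cos\pi\rho_0$ with $\rho_0\in[1/3,2/3]$. A constant conjugation, bounded uniformly in $E$, brings $S_E$ to the form $R_\varphi U_g$ with $|\varphi-2\pi\rho_0|_r+|g|_r=O(\lambda)$. The rotation number is the continuous function $\rho(E)=1-N(\alpha,E)$; see~\cite{He,Da}. By \eqref{eq:rot}, $\rho(E)=\rho_0+O(\lambda)$. So, for small $\lambda$, Theorem~\ref{thm:cocycle} applies to every energy in
\[
G=\{E\in[-1,1]:\rho(E)\notin\RR\},
\]
and $\rho(G)\supset[2/5,3/5]\setminus\RR$ has positive measure.

We conclude as in~\cite{AFK}. Let $E\in G$. The conjugacy to rotations gives $L(\alpha,E)=0$ and $L(\alpha,E+i\delta)\le C_E\delta$. By the Thouless formula,
\[
\tfrac12\log2\,\big(N(\alpha,E+\delta)-N(\alpha,E-\delta)\big)\le L(\alpha,E+i\delta)-L(\alpha,E)\le C_E\delta .
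\]
Thus $\rho$ is Lipschitz at each point of $G$, and it maps null subsets of $G$ to null sets. Hence $\mes G>0$. Since $L=0$ on $G$, there is absolutely continuous spectrum for every $\theta$.\qed

\section{Absence of absolutely continuous spectrum}\label{sec:abs}

Let $\alpha$, $\varepsilon$, $\beta_n$, $q_n$, $k_n$ be as in Definition~\ref{def:unb}. We drop the index $n$ and put $m=|k|$. Constants $C,c>0$ do not depend on $n$, and $o(1)$ refers to $n\to\infty$. Since $\|k\cdot\alpha\|\le m\|\alpha-\beta\|\to0$, we have $m\to\infty$.

\subsection{The periodic approximants}
The operator $H_\theta:=H_{\beta,\theta}$ has period $q$. Let $\Sigma_\theta$, $L_\theta$ and $N_\theta$ be its spectrum, Lyapunov exponent and integrated density of states. The Thouless formula holds for each $\theta$, and $L(\beta,E)=\int L_\theta(E)\,d\theta$. Let $H^\pm_\theta$ be the restriction of $H_\theta$ to the $q$-dimensional space $\{\psi:\psi(\cdot+q)=\pm\psi\}$.

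By Floquet theory \cite[Chapter 7]{Te}, $\Sigma_\theta$ has $q-1$ gaps $(a_j(\theta),b_j(\theta))$, some possibly empty, and $N_\theta(E)=j/q$ exactly when $a_j\le E\le b_j$. The edges $a_j\le b_j$ are two consecutive eigenvalues of $H_\theta^+$ or of $H_\theta^-$. In particular they are $C$-Lipschitz in $\theta$.

\begin{lemma}\label{lem:CT}
$\dist(E,\Sigma_\theta)\le2\sinh L_\theta(E)$ for all $E\in\Rr$.
\end{lemma}
\begin{proof}
For $E\notin\Sigma_\theta$ and $L=L_\theta(E)$, there is a solution of $H_\theta\psi=E\psi$ with $\psi(\cdot+q)=\pm e^{qL}\psi$. The sequence $u(l)=e^{-Ll}\psi(l)$ satisfies
\[
(H_\theta^\pm-E)u=(1-e^L)u(\cdot+1)+(1-e^{-L})u(\cdot-1).
\]
The right side has norm at most $2\sinh L$ times that of $u$, and the eigenvalues of the self-adjoint matrix $H_\theta^\pm$ lie in $\Sigma_\theta$.
\end{proof}

We need two lower bounds. Let
\[
M_j:=\int_{\Tt^d}\langle\delta_0,H_\theta^j\delta_0\rangle e^{-2\pi ik\cdot\theta}d\theta,\qquad
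D^\pm(\theta):=\prod_{i<l}\big(E^\pm_i(\theta)-E^\pm_l(\theta)\big)^2,
\]
where the $E_i^\pm$ are the eigenvalues of $H_\theta^\pm$.

\begin{proposition}\label{prop:lower}
In both cases of Theorem~\ref{thm:absence} there is a constant $C$ such that, along a subsequence,
\begin{enumerate}
\item $|M_j|\ge e^{-Cm}$ for some $1\le j\le Cm$;
\item $\int_{\Tt^d}\log|D^\pm(\theta)|\,d\theta\ge-Cq^2\log q$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app:lower}. From now on we work along this subsequence.

\subsection{The resonance moves the spectrum}
Put
\[
\hat N(E):=\int_{\Tt^d}N_\theta(E)e^{-2\pi ik\cdot\theta}d\theta .
\]

\begin{lemma}\label{lem:move}
$L(\beta,E)+\pi|\hat N(E)|\ge q^{-\varepsilon/8}$ for all $E\in[-E_*,E_*]$ outside a set of measure $o(1)$.
\end{lemma}
\begin{proof}
Let $f(z)$ be the $k$-th Fourier coefficient in $\theta$ of $\int\log(1-E/z)\,dN_\theta(E)$. It is holomorphic outside $[-E_*,E_*]$, including at infinity. As $k\ne0$, we may replace $\log(1-E/z)$ by $\log(z-E)$. The resulting integral has real part $L_\theta(z)\in[0,\log(|z|+E_*)]$ and imaginary part in $[-\pi,\pi]$. So $|f|\le C$ by the maximum principle, and since $L_\theta\ge0$,
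\begin{equation}\label{eq:bdry}
|f(E\pm i0)|\le L(\beta,E)+\pi|\hat N(E)| .
\end{equation}
The $j$-th moment of $dN_\theta$ is the average of $\langle\delta_0,H_{\theta+l\beta}^j\delta_0\rangle$ over $0\le l<q$. Because $k\cdot\beta\in\Zz$, its $k$-th Fourier coefficient is $M_j$. Thus $f(z)=-\sum_{j\ge1}M_jz^{-j}/j$. By Proposition~\ref{prop:lower}~(1) and Cauchy's inequality, $|f|\ge e^{-Cm}$ at some point of the circle $|z|=2E_*$.

The function $F(u)=f(E_*(u+u^{-1})/2)$ is holomorphic and bounded by $C$ on the unit disc, and $|F|\ge e^{-Cm}$ at some point of a fixed compact subset. The Poisson--Jensen inequality gives $\int\log^-|F(e^{ix})|\,dx\le Cm$, where $\log^-=\max(0,-\log)$. With \eqref{eq:bdry},
\[
\int_{-E_*}^{E_*}\log^-\big(L(\beta,E)+\pi|\hat N(E)|\big)\,dE\le Cm .
\]
So the exceptional set has measure at most $Cm/\log q=o(1)$.
\end{proof}

\subsection{Crossing the gaps}
Put $\gamma=\exp(-q^{1+\varepsilon/2})$. Let $Y$ be the set of $E\in[-E_*,E_*]$ such that $\dist(E,\Sigma_\theta)<\gamma/2$ for every $\theta$.

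\begin{lemma}\label{lem:cross}
$\int_Y|\hat N(E)|\,dE\le Cq^{-\varepsilon/4}$.
\end{lemma}
\begin{proof}
Let $X_j=\{\theta:b_j(\theta)-a_j(\theta)<\gamma\}$. Every difference of eigenvalues is at most $2E_*$ in modulus, and the gap lengths are among these differences. So Proposition~\ref{prop:lower}~(2) gives $\sum_j\int\log\big(2E_*/(b_j-a_j)\big)\,d\theta\le Cq^2\log q$. Hence
\begin{equation}\label{eq:X}
\sum_{j=1}^{q-1}\mes X_j\le Cq^{1-\varepsilon/2}\log q .
\end{equation}

Fix $\theta\in\Tt^d$ and $x\in[0,1]^d$. For $s\in[0,1]$ let $c_j(s)$ be the midpoint of the $j$-th gap at $\theta+sx$, and put $S_j=\{s\in[0,1]:\theta+sx\in X_j\}$. Let $E\in Y$. There are at least $q|N_\theta(E)-N_{\theta+x}(E)|-1$ integers $j$ for which $j/q$ lies strictly between $N_\theta(E)$ and $N_{\theta+x}(E)$. For such $j$, the energy $E$ is below the $j$-th gap at one end of the segment and above it at the other. So $E=c_j(s)$ for some $s$, and $s\in S_j$ because $E\in Y$. As $c_j$ is $C$-Lipschitz,
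\[
\int_Y\big(q|N_\theta(E)-N_{\theta+x}(E)|-1\big)\,dE\le\sum_j\mes c_j(S_j)\le C\sum_j\mes S_j .
\]
Now average over $\theta$ and $x$. The average of $\mes S_j$ is $\mes X_j$, and the average of $|N_\theta(E)-N_{\theta+x}(E)|$ is at least $|\hat N(E)|$. By \eqref{eq:X},
\[
\int_Y|\hat N|\le\frac{2E_*}q+Cq^{-\varepsilon/2}\log q\le Cq^{-\varepsilon/4}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:per}
$L(\beta,E)\ge c\gamma^{d+1}$ for all $E\in[-E_*,E_*]$ outside a set of measure $o(1)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:cross}, $\pi|\hat N|\le\frac12q^{-\varepsilon/8}$ on $Y$ outside a set of measure $Cq^{-\varepsilon/8}$. By Lemma~\ref{lem:move}, $L(\beta,E)\ge\frac12q^{-\varepsilon/8}$ on $Y$ outside a set of measure $o(1)$.

If $E\notin Y$, then $\dist(E,\Sigma_{\theta_0})\ge\gamma/2$ for some $\theta_0$. Hence $\dist(E,\Sigma_\theta)\ge\gamma/4$ for $\|\theta-\theta_0\|\le c\gamma$. On this ball $L_\theta(E)\ge c\gamma$ by Lemma~\ref{lem:CT}, and we integrate over $\theta$.
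\end{proof}

\subsection{Dependence on the frequency}

\begin{lemma}\label{lem:L2}
$\int_\Rr|L(\alpha,E)-L(\beta,E)|^2\,dE\le C\|\alpha-\beta\|^{1/2}$.
\end{lemma}
\begin{proof}
Let $N_l(\alpha,E)$ be the average over $\theta$ of the proportion of eigenvalues below $E$ of the restriction of $H_{\alpha,\theta}$ to $\{1,\dots,l\}$. Cutting a bond is a perturbation of rank two, so $|N-N_l|\le2/l$ for every frequency. The eigenvalues of the restrictions for $\alpha$ and $\beta$ differ by at most $Cl\|\alpha-\beta\|$. Thus $\nu=N(\alpha,\cdot)-N(\beta,\cdot)$, which vanishes outside $[-E_*,E_*]$, satisfies
\[
\int\nu^2\le\int|\nu|\le C/l+Cl\|\alpha-\beta\| .
\]
Take $l=\lceil\|\alpha-\beta\|^{-1/2}\rceil$. By the Thouless formula and an integration by parts, $L(\alpha,\cdot)-L(\beta,\cdot)$ is $\pi$ times the Hilbert transform of $\nu$. This transform is an isometry of $L^2(\Rr)$.
\end{proof}

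\subsection{Proof of Theorem~\ref{thm:absence}}
Let $Z=\{E:L(\alpha,E)=0\}\subset[-E_*,E_*]$. By Proposition~\ref{prop:per}, Lemma~\ref{lem:L2} and Chebyshev's inequality,
\[
\mes Z\le o(1)+C\gamma^{-2d-2}\|\alpha-\beta\|^{1/2}
\le o(1)+C\exp\big((2d+2)q^{1+\varepsilon/2}-\tfrac12q^{1+\varepsilon}\big).
\]
Letting $n\to\infty$ gives $\mes Z=0$, so there is no absolutely continuous spectrum. Since $\|q\alpha\|\le q\exp(-q^{1+\varepsilon})$, Gordon's theorem excludes eigenvalues.\qed

\appendix

\section{Proof of Proposition~\ref{prop:elim}}\label{app:elim}

All norms are in $\A_r$, and $C$ denotes absolute constants. A direct computation gives
\[
U_aU_b=R_\chi U_c,\qquad e^{i\chi}=\frac{1+a\bar b}{1+\bar ab},\qquad c=\frac{a+b}{1+a\bar b}.
\]
Put $w=-e^{-i\varphi}h^+$. By \eqref{eq:comm}, the conjugate of $R_\varphi U_g$ by $U_h$ is $R_\varphi U_wU_gU_h=R_{\varphi'}U_{g'}$, with
\[
\varphi'=\varphi+\chi(w,g,h),\qquad g'=w+g+h+\kappa(w,g,h).
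\]
Here $\chi$ is real, and $\chi$ and $\kappa$ are convergent power series in $w,g,h$ and their conjugates, with no terms of degree less than two. Moreover $\kappa(0,g,0)=0$.

Write $\varphi=2\pi\rho+\psi$. Then $g'=g+\mathcal Lh+\mathcal N(h)$, where
\[
\mathcal Lh=h-e^{-2\pi i\rho}h^+,\qquad
\mathcal N(h)=e^{-2\pi i\rho}(1-e^{-i\psi})h^++\kappa(w,g,h).
\]
We have $\mathcal N(0)=0$. On the ball $|h|\le|g|/\sigma\le\sigma^2$, the map $\mathcal N$ is Lipschitz with constant $C\sigma^2\le\sigma$, provided $\sigma_*$ is small. Hence $|\mathcal N(h)|\le|g|$ there.

Let $\Pi$ be the projection onto the modes with $\|k\cdot\alpha-\rho\|>\sigma$. The operator $\mathcal L$ multiplies the $k$-th coefficient by $1-e^{2\pi i(k\cdot\alpha-\rho)}$. So it is invertible on the range of $\Pi$, with inverse of norm at most $1/(4\sigma)$. Therefore
\[
h\longmapsto-\mathcal L^{-1}\Pi\big(g+\mathcal N(h)\big)
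\]
maps the ball into itself and is a contraction. At its fixed point, $g'=(1-\Pi)(g+\mathcal N(h))$. This gives (1) and $|g'|\le2|g|$. Finally $|\chi|\le C\sigma^4\le\sigma^3$, which completes (2).\qed

\section{Proof of Proposition~\ref{prop:lower}}\label{app:lower}

\subsection{The potential $v_0$}
Expand $H_\theta^m$ into words in the Laplacian and the potential. A word containing the Laplacian contributes a trigonometric polynomial of $\ell^1$-degree less than $m$. Hence only $(\lambda v_0)^m$ contributes to the mode $k$, and
\[
M_m=\lambda^m\,\frac{m!}{|k_1|!\cdots|k_d|!},
\]
where $k_1,\dots,k_d$ now denote the coordinates of $k$. This proves (1).

Let $z_p=e^{2\pi i\theta_p}$ and $\zeta_p=e^{2\pi i\beta_p}$ for $1\le p\le d$, and regard $H^\pm$ and $D^\pm$ as Laurent polynomials in $z$. The matrix $uH^\pm(z/u)$ is a polynomial in $u\in\Cc$. At $u=0$ it is diagonal, with entries $\lambda\sum_p\zeta_p^lz_p$ for $0\le l<q$. So $u^{q(q-1)}D^\pm(z/u)$ is a polynomial in $u$ whose value at $0$ is
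\[
\prod_{0\le i<l<q}\Big(\lambda\sum_p(\zeta_p^i-\zeta_p^l)z_p\Big)^2 .
\]
By Jensen's inequality on $|u|=1$, the integral of $\log|D^\pm|$ over $\Tt^d$ is at least that of the logarithm of the modulus of this product. Jensen's inequality also gives $\int\log|\sum_pc_pz_p|\,d\theta\ge\log\max_p|c_p|$. As $\beta$ has order $q$, we have $\max_p|\zeta_p^i-\zeta_p^l|\ge4/q$ for $i\ne l$. Thus
\[
\int\log|D^\pm|\,d\theta\ge q(q-1)\log(4|\lambda|/q),
\]
which proves (2).

\subsection{Potentials with a single nondegenerate maximum}
Both $M_j$ and $D^\pm$ are polynomials in $\lambda$, of degrees at most $j$ and $q(q-1)$. Their top coefficients are
\begin{equation}\label{eq:lead}
\widehat{v^j}(k)\qquad\text{and}\qquad\prod_{0\le i<l<q}\big(v(\theta+i\beta)-v(\theta+l\beta)\big)^2 .
\end{equation}
We bound these first. We may assume that the maximum of $v$ is at $0$.

\begin{lemma}\label{lem:laplace}
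For $m=|k|$ large, there is $1\le j\le Cm$ with $|\widehat{v^j}(k)|\ge e^{-Cm}$.
\end{lemma}
\begin{proof}
Let $\tau=bm$, with $b$ a large constant, and put $u=2\pi k/\tau$ and $\Phi(\theta)=v(\theta)-iu\cdot\theta$. As $|u|=2\pi/b$ is small, $\Phi$ has a complex critical point $\theta_u=O(|u|)$. For $b$ large,
\[
\operatorname{Re}\Phi(\theta_u+x)\le\operatorname{Re}\Phi(\theta_u)-c|x|^2,\qquad x\in[-\tfrac12,\tfrac12]^d .
\]
Near $x=0$ this follows from the nondegeneracy of the maximum, and elsewhere from its uniqueness. The function $e^{\tau\Phi}$ is periodic, so we can move the torus of integration to $\theta_u+\Tt^d$. Laplace's method gives, uniformly in $u$,
\[
\widehat{e^{\tau v}}(k)=e^{\tau\Phi(\theta_u)}(2\pi/\tau)^{d/2}\big(\det(-v''(\theta_u))^{-1/2}+o(1)\big).
\]
Hence $\big|\sum_{j\ge1}\widehat{v^j}(k)\,\tau^j/j!\big|\ge e^{-C_1m}$. If $C_2$ is large, the terms with $j>C_2m$ contribute at most $\frac12e^{-C_1m}$. Thus $|\widehat{v^j}(k)|\ge\frac12e^{-C_1m-\tau}$ for some $j\le C_2m$.
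\end{proof}

\begin{lemma}\label{lem:loj}
$\int\log|v(\theta+x)-v(\theta)|\,d\theta\ge\log\|x\|-C$ for all $x\in\Tt^d\setminus\{0\}$.
\end{lemma}
\begin{proof}
The functions $(v(\cdot+x)-v)/\|x\|$, together with the directional derivatives that are their limits as $x\to0$, form a compact family of holomorphic functions on a fixed complex strip. None of them is zero, because the maximum is unique and nondegenerate. We use the uniform \L ojasiewicz inequality \cite[Lemma 6.1]{DK}: each nonzero bounded holomorphic function on the strip has a neighbourhood in which all functions $f$ satisfy $\mes\{\theta\in\Tt^d:|f(\theta)|<t\}\le Ct^c$ for all $t>0$. By compactness, $\int\log|f|$ is bounded below on the family.
\end{proof}

By Lemma~\ref{lem:loj}, the logarithm of the product in \eqref{eq:lead} has integral at least $-Cq^2\log q$. For each large $n$ choose $j$ by Lemma~\ref{lem:laplace}, and define
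\[
\Xi_n(\lambda)=\frac{\log^-|M_j|}m+\sum_\pm\frac1{q^2\log q}\max\Big\{0,-\int\log|D^\pm|\,d\theta\Big\}.
\]
The proposition holds for every $\lambda$ with $\liminf_n\Xi_n(\lambda)<\infty$. Let $\mathcal E$ be the Borel set of the other $\lambda$, and suppose that it has positive Hausdorff dimension.

By Frostman's lemma, $\mathcal E$ carries a compactly supported probability measure $\mu$ with $\int\log|\lambda-z|\,d\mu(\lambda)\ge-C$ for all $z\in\Cc$. A polynomial $P$ with leading coefficient $c_P$ then satisfies
\[
\int\log|P|\,d\mu\ge\log|c_P|-C\deg P .
\]
Apply this to $M_j$, and to $D^\pm(\theta)$ for each $\theta$. On the support of $\mu$ we also have the upper bounds $|M_j|\le e^{Cm}$ and $|D^\pm|\le e^{Cq^2}$. It follows that $\int\Xi_n\,d\mu\le C$. By Fatou's lemma, $\liminf_n\Xi_n<\infty$ for $\mu$-almost every $\lambda$, a contradiction. So $\mathcal E$ has Hausdorff dimension zero.\qed

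\end{document}
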